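\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\com}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Density of curves in Calabi-Yau 3-folds]
{$K3$ fibrations and the density of curves in Calabi-Yau 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Calabi-Yau 3-fold with a non-isotrivial $K3$ fibration. We prove that, in every genus, the algebraic curves of $X$ are dense in the moduli space of curves for the classical topology. They can also be made to pass arbitrarily close to any finite set of points. If the fibers are reduced, Runge's approximation theorem holds for maps to $X$ in every genus, up to a small change of the complex structure of the domain.

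Both results follow from an $h$-principle for multisections of nonnegative expected dimension. The curves are assembled from long chains of spheres which close up near Noether-Lefschetz points. The chains are modeled on the 32 lines of a Kummer surface and are carried to the fibers by the ergodicity of periods.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Curves in Calabi-Yau 3-folds}
Let $X$ be a nonsingular projective complex 3-fold. In every genus $g$,
$$\dim^{vir}\overline{M}_g(X,\beta)=-K_X\cdot\beta .$$
If $K_X$ is trivial, we therefore expect a countable set of curves of genus $g$. Gromov-Witten theory counts them virtually, but does not say which Riemann surfaces occur in $X$ or where they lie.

A {\em $K3$ fibration} is a morphism
$$\pi:X\rightarrow\proj^1$$
whose general fiber is a $K3$ surface. It is {\em non-isotrivial} if the period map is not constant. The STU model, used by Klemm, Maulik, Pandharipande, and Scheidegger \cite{KMPS} to prove the Yau-Zaslow conjecture, is an example. For fibrations with nodal fibers, the curves contained in fibers are counted by Noether-Lefschetz numbers \cite{MP} together with the Yau-Zaslow and Katz-Klemm-Vafa formulas \cite{KMPS,PT}. We study the curves which dominate the base.

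Every 3-fold contains nonsingular curves of all sufficiently large genera \cite{Chen}. In low genus, curves have been constructed on general members of particular families of Calabi-Yau 3-folds, see \cite{Cl,Kley}. Hassett and Tschinkel \cite{HT} found Zariski dense sets of sections for very general pencils of $K3$ surfaces of low degree. Li \cite{Li} found infinitely many isolated sections for certain Calabi-Yau $K3$ fibrations. Density in the classical topology was proven for rational curves on general $K3$ surfaces by Chen and Lewis \cite{CL}. Our main result holds in all genera, with no generality assumption on $X$ and no condition on the singular fibers.

\begin{Theorem}\label{dense}
Let $\pi:X\rightarrow\proj^1$ be a non-isotrivial $K3$ fibration with $K_X$ trivial, and let $2g-2+n>0$. The points
$$\Big([C,c_1,\dots,c_n],\ f(c_1),\dots,f(c_n)\Big)\in M_{g,n}\times X^n,$$
where $f:C\rightarrow X$ is a morphism birational onto its image, are dense in the classical topology.
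\end{Theorem}

So a single Calabi-Yau 3-fold contains curves whose normalizations approximate every compact Riemann surface. The hypothesis on the period map cannot be dropped. In a free quotient $(K3\times E)/\Z_2$, with $E$ an elliptic curve, all rational curves lie in fibers.

\begin{Theorem}\label{runge}
Assume in addition that the fibers of $\pi$ are reduced. Let $(C,j)$ be a compact connected Riemann surface, and let $f$ be a holomorphic map to $X$ defined near a compact subset $K\subsetneq C$. There exist complex structures $j_k\rightarrow j$ and holomorphic maps
$$f_k:(C,j_k)\rightarrow X,$$
birational onto their images, which converge to $f$ uniformly on $K$. In genus $0$, we may take $j_k=j$.
\end{Theorem}

Complex structures always converge in the $C^\infty$ topology. As a special case, every holomorphic disc in $X$ is a locally uniform limit of rational curves.

\subsection{Multisections}\label{multi}
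Let $\pi$ be a non-isotrivial $K3$ fibration, now with arbitrary $K_X$. Let $\Sigma\subset\proj^1$ consist of $\infty$ and the critical values of $\pi$, and let
$$B=\proj^1\setminus\Sigma\subset\com .$$
A {\em topological multisection} is a continuous map $f:C\rightarrow X$ from a compact connected Riemann surface for which
$$\varphi=\pi\circ f$$
is holomorphic and nonconstant, and which satisfies two conditions:
\begin{enumerate}
\item[(i)] near each point over $\Sigma$, the map $f$ is holomorphic and meets the reduced fiber transversely at a nonsingular point,
\item[(ii)] the ramification points of $\varphi$ over $B$ are simple, and $f$ is a holomorphic immersion near each of them.
\end{enumerate}
The {\em canonical degree} of $f$ is $K_X\cdot f_*[C]$.

Suppose $f$ is holomorphic near a compact set $K$. A sequence of topological multisections $f_k:(C,j_k)\rightarrow X$ with the same canonical degree as $f$ {\em approximates $f$ on $K$} if
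$$j_k\rightarrow j,\qquad \pi\circ f_k\rightarrow\varphi\ \text{ uniformly},$$
and, on a fixed neighborhood of $K$, the $f_k$ are holomorphic and converge uniformly to $f$.

\begin{Theorem}\label{hp}
Let $f$ be a topological multisection which is holomorphic near a compact set $K\subsetneq C$. If
$$-K_X\cdot f_*[C]\geq0,$$
then $f$ is approximated on $K$ by holomorphic multisections.
\end{Theorem}

The hypothesis is exactly the nonnegativity of the expected dimension. If $K_X$ is trivial and every fiber has a reduced component, then every simple cover of $\proj^1$ unbranched over $\Sigma$ lifts to a topological multisection, since $K3$ surfaces are simply connected. The covers which lift holomorphically to $X$ are therefore dense in every Hurwitz space of simple covers.

\subsection{Plan of the proof}
We correct the failure of $f$ to be holomorphic by inserting a large number of small bubbles. From a distance, a bubble looks like a source term in the Cauchy-Riemann equation. A point of $X$ is {\em flexible} if sources are available there in all directions. There are four steps.
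\begin{enumerate}
\item[(i)] If the expected dimension is nonnegative, $\db f$ can be removed wherever $f$ takes flexible values (Section \ref{sources}).
\item[(ii)] Sources are constructed from long chains of spheres on small deformations of a Kummer surface (Section \ref{chains}). The neck sizes are partial sums of periods, which we keep bounded. Each end of a chain is closed by moving its base point close to a Noether-Lefschetz point. All estimates are independent of the length of the chain.
\item[(iii)] Almost every fiber of $\pi$ is such a deformation, and a maximum principle spreads flexibility over the whole fiber (Section \ref{periods}).
\item[(iv)] The remaining fibers lie over a set of measure $0$, which can be avoided (Section \ref{proofs}).
\end{enumerate}

Approximation by grafting many small spheres is due to Donaldson \cite{Don} and Gournay \cite{Gou}, see also \cite{stab}. Its algebraic relative is the smoothing of combs in \cite{GHS}. These arguments use rational curves which move freely, and a Calabi-Yau 3-fold has none. Step (ii) supplies the replacement. Chains of pseudo-holomorphic spheres were glued for a different purpose in \cite{Gou2}. Step (iii) rests on Verbitsky's application \cite{V1,V2} of Ratner's theorem, which has been used in a similar way for the Kobayashi pseudometric \cite{KLV} and the Oka property \cite{XZ}.

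The method gives no bound on the projective degrees of the curves. We do not show that they are embedded or isolated, and we draw no conclusion about the values of Gromov-Witten invariants.

\section{Sources}\label{sources}

\subsection{Definitions}
Let $b$ be the coordinate on $B$, and let $\cG\subset\pi^{-1}(B)$ be open. A continuous map from a Riemann surface to $X$ is {\em $\cG$-holomorphic} if it is holomorphic near every point which is mapped outside of $\cG$. For $\cG=\emptyset$, the map is simply holomorphic.

A {\em chart} is a holomorphic open embedding
$$\Omega\times U\rightarrow\pi^{-1}(B)$$
over $B$ which extends to a neighborhood of the closure. Here, $\Omega\subset B$ is a disc and $U\subset\com^2$ is a ball. We write $\frac12U$ for the concentric ball of half the radius. Local sections of $\pi$ lying in the chart are viewed as maps to $U$.

Let $\Delta\subset\Omega$ be a closed disc. A {\em $\cG$-source} on $\Delta$ is a bounded holomorphic map
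$$S:C^0(\Delta,U)\rightarrow L^\infty(\Delta,\com^2),$$
with values supported in a fixed compact subset of the interior of $\Delta$, which has the following property. Every weak solution $w\in C^0(\Delta,U)$ of
\begin{equation}\label{src}
\partial w/\partial\bar b=S(w)
\end{equation}
agrees near $\partial\Delta$ with a $\cG$-holomorphic section of $\pi$ over $\Delta$. That section may leave the chart. The {\em mean}
$$\overline S:U\rightarrow\com^2$$
sends $x$ to the average over $\Delta$ of $S(x)$, where $x$ is viewed as a constant map.

Sources on disjoint discs inside $\Delta$ add up to a source on $\Delta$. Sources can be moved from one chart to another, since both sides of \eqref{src} transform as vertical tangent vectors.

Let $J_0$ be the space of constant maps $U\rightarrow\com^2$. Let $J_1$ be the space of affine maps with trace-free linear part. Maps on $U$ are given the sup norm. A chart is {\em $k$-flexible} with respect to $\cG$ if there is a constant $M$ with the following property. For each $R$, each disc $\Delta\subset\Omega$ of radius less than some $h_0(R)>0$, and each $A\in J_k$ with $\|A\|\leq R$, there is a $\cG$-source on $\Delta$ satisfying
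\begin{equation}\label{flex}
\sup_w\|S(w)\|_\infty\leq M\|A\|,\qquad \|\overline S-A\|\leq\tfrac1{100}\|A\| .
\end{equation}
The points of $\Omega\times\frac12U$ are then called $k$-flexible. Let $\cG^+$ be the open set of $0$-flexible points. Inside $\cG$, a bump function times a constant vector is a source, so
$$\cG\subset\cG^+ .$$

\subsection{Clusters}
Let $Q\subset\Omega$ be a square of side $h$. A {\em cluster} is a finite set of sources $S_i$ on disjoint discs $\Delta_i\subset Q$. Its mean is
$$T=h^{-2}\sum_i\text{area}(\Delta_i)\,\overline S_i .$$
Matrices are given the operator norm.

\begin{Lemma}\label{cluster}
Fix a $0$-flexible chart and $R>0$. Let $h$ be small, and let $x\in\frac12U$.
\begin{enumerate}
\item[(i)] For $a\in\com^2$ with $|a|\leq R$, there is a cluster with
$$|T(x)-a|\leq h,\qquad\|T\|\leq2|a| .$$
\item[(ii)] If the chart is $1$-flexible and $\Lambda$ is a trace-free matrix with $|\Lambda|\leq R$, there is a cluster with
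$$|T(x)|\leq h,\qquad|DT(x)-\Lambda|\leq\tfrac1{10}|\Lambda| .$$
\end{enumerate}
The sources are bounded in terms of $R$ and the chart alone.
\end{Lemma}

\begin{proof}
Choose disjoint discs $\Delta_i\subset Q$ of radius $2^{-i-3}h$ for $i\geq0$. Let $a_1=a$. For $i\geq 1$, apply \eqref{flex} on $\Delta_i$ to the constant $h^2a_i/\text{area}(\Delta_i)$, and set
$$a_{i+1}=a_i-h^{-2}\text{area}(\Delta_i)\,\overline S_i(x) .$$
Then $|a_{i+1}|\leq|a_i|/100$, while the areas decrease only by a factor of 4. The sources are thus uniformly bounded. Stopping when $|a_{i+1}|\leq h$ proves (i).

For (ii), let $A(x')=\Lambda(x'-x)$. A source on $\Delta_0$ contributes $A+e$ to the mean, with $\|e\|\leq\|A\|/100$. Add the cluster of (i) for $a=-e(x)$. Then $\|T-A\|\leq3\|A\|/100$. If $U$ has radius $\varrho$, we have $\|A\|\leq\frac32\varrho|\Lambda|$. Cauchy's estimate yields $|DT(x)-\Lambda|\leq\frac9{100}|\Lambda|$.
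\end{proof}

\subsection{The Cauchy-Riemann equation}
Let $f$ be a topological multisection. After a small change near the compact set where $f$ is not holomorphic, we may assume $f$ is smooth. Let $p$ be the number of ramification points of $\varphi$ over $B$.

Let $X_C$ be the normalization of $X\times_{\proj^1}C$. By condition (i) of Section \ref{multi}, the map $f$ lifts to a section along which $X_C\rightarrow C$ is a submersion. Along this section, $X_C\rightarrow X$ is \'etale except for simple ramification over the $p$ points. If $\sN$ is the vertical tangent bundle along the section, Riemann-Roch gives
\begin{equation}\label{index}
\chi(\sN)+p=-K_X\cdot f_*[C].
\end{equation}

Choose local fiber coordinates centered on the section. View them as maps to $\sN$ with the identity as fiber derivative at the center, and average them by a partition of unity on $C$. The inverse $\Theta$ is a tubular neighborhood of the section which is holomorphic on each fiber. For a small section $\sigma$ of $\sN$, the fiber derivative of $\Theta$ identifies $\db(\Theta\circ\sigma)$ with
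$$\db_0\sigma+\mu(\sigma).$$
Here, $\db_0$ is a fixed Cauchy-Riemann operator on $\sN$, and $\mu$ is a smooth bundle map, holomorphic on fibers, with $\mu(0)=\db f$.

We also let the $p$ branch points move. Near a ramification point, write $\varphi=\beta+\zeta^2$. Choose a {\em ramification disc} $|\zeta|\leq\rho$ on which $f$ is holomorphic and lies in a chart. Write $w=w_++w_-$ for the even and odd parts of a $\com^2$-valued function of $\zeta$. Let $\chi$ be a radial cutoff function on the disc, equal to 1 for $|\zeta|\leq\rho/2$. For small $\tau\in\com$, consider
\begin{equation}\label{ram}
\db w=-\ell_\tau\,w_-\,\db\chi,\qquad \ell_\tau=\tfrac12\log(1-\tau/\zeta^2).
\end{equation}
If $w$ is a solution, then $w_++e^{\chi\ell_\tau}w_-$ is holomorphic for $|\zeta|>\rho/4$ and equals $w$ near the boundary. For $|\zeta|<\rho/2$, we have $w=w_0(\zeta^2)+\zeta w_1(\zeta^2)$ with $w_0,w_1$ holomorphic. In the coordinate $z=\zeta e^{\ell_\tau}$, the modified function is
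$$w_0(z^2+\tau)+z\,w_1(z^2+\tau).$$
A solution of \eqref{ram} close to $f$ therefore gives a holomorphic lift of the cover $b=\beta+\tau+z^2$. The lift and the complex structure converge to the original ones as $(w,\tau)\rightarrow(f,0)$.

Let $\cE=C^0(C,\sN)\oplus\com^p$. For small $(\sigma,\tau)\in\cE$, let $\nu(\sigma,\tau)$ be the sum of the right sides of \eqref{ram}, written in the tubular neighborhood. Define
$$\mathcal F(\sigma,\tau)=\db_0\sigma+\mu(\sigma)-\nu(\sigma,\tau).$$
Let $A$ be a bounded measurable $(0,1)$-form with values in $\text{End}(\sN)$ which vanishes on the ramification discs. By \eqref{index}, the operator
$$\cD_A=D\mathcal F(0)-A:\ W^{1,4}(\sN)\oplus\com^p\rightarrow L^4(\Lambda^{0,1}\otimes\sN)$$
is Fredholm of index $-K_X\cdot f_*[C]$. We assume for the rest of Section \ref{sources} that the index is nonnegative.

\subsection{Solving the equation}
Let $O\subset C$ be a nonempty open set, disjoint from the ramification discs, on which $\varphi$ is injective and $f$ lies in a chart. Over $O$, forms with values in $\text{End}(\sN)$ are matrix-valued functions.

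\begin{Lemma}\label{onto}
If $\cD_A$ is not surjective, there are an arbitrarily small square $Q\subset O$ and a trace-free matrix $\Lambda$ for which
$$\dim\operatorname{coker}\cD_{A+A'}<\dim\operatorname{coker}\cD_A$$
whenever $A'$ is supported on $Q$ and satisfies $|A'-\Lambda|\leq\frac12|\Lambda|$ there.
\end{Lemma}

\begin{proof}
The restriction of $\cD_A$ to $\tau=0$ is a Cauchy-Riemann operator with bounded coefficients. It defines a holomorphic structure on $\sN$ with continuous local frames. A nonzero functional on the cokernel is given by a holomorphic section $\sigma^*$ of $\sN^*\otimes K_C$.

Since the index is nonnegative, there is also a nonzero $(\sigma,\tau)$ in the kernel. Outside the ramification discs, $\sigma$ is holomorphic. Suppose $\sigma$ vanishes identically there. On the $i^{th}$ punctured ramification disc,
$$\sigma-\tau_i\,\chi f_-/2\zeta^2$$
is holomorphic and vanishes near the boundary, so it is zero. Since $f$ is an immersion at $\zeta=0$, the function $f_-/\zeta^2$ has a pole. Hence $\tau_i=0$ and $\sigma=0$, a contradiction.

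Choose a point of $O$ where $\sigma$ and $\sigma^*$ are both nonzero. Any unit vector of $\com^2$ is carried to any other by a trace-free unitary matrix, namely a reflection times a scalar. So there is such a matrix $\Lambda_1$ with $\sigma^*(\Lambda_1\sigma)=|\sigma^*||\sigma|$ at the point. Fix a small square $Q$ around the point, and let $\Lambda=t\Lambda_1$ for $t>0$. Then
$$\text{Re}\int_Q\sigma^*(A'\sigma)\geq ct,\qquad c>0,$$
for all $A'$ as in the statement. For small $t$, the cokernel of $\cD_{A+A'}$ is the cokernel of a map $\ker\cD_A\rightarrow\operatorname{coker}\cD_A$ of the form $-A'+O(t^2)$. By the inequality, this map is nonzero.
\end{proof}

\begin{Lemma}\label{ift}
Suppose $\cD_A$ is surjective. Let $P_k$ be uniformly bounded holomorphic maps from a ball about $0\in\cE$ to $L^\infty(\Lambda^{0,1}\otimes\sN)$. Assume that $P_k(0)$ and $DP_k(0)e$ tend weakly to $0$ for every $e\in\cE$. Then, for large $k$, the equation
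$$\cD_Ae+P_k(e)=0$$
has a solution $e_k$, and $e_k\rightarrow0$ in $\cE$.
\end{Lemma}

\begin{proof}
Let $I$ be a bounded right inverse of $\cD_A$, and let $\cE'=C^{1/4}(C,\sN)\oplus\com^p$. The inclusions $W^{1,4}\subset C^{1/4}\subset C^0$ are compact. By the first, $IP_k(0)$ and $I\,DP_k(0)e$ tend to 0 in $\cE'$. The operators $I\,DP_k(0):\cE\rightarrow\cE'$ are uniformly bounded. By the second inclusion, they tend to 0 in norm as operators on $\cE'$. Cauchy's estimates bound the second derivatives of $P_k$. Hence $-IP_k$ is a contraction of a small ball in $\cE'$ for large $k$, with fixed point tending to 0.
\end{proof}

\subsection{Approximation}

\begin{Proposition}\label{null}
Let $f$ be holomorphic near a compact set $K\subsetneq C$, and let $Z\subset\proj^1$ be compact of measure $0$. Then $f$ is approximated on $K$ by topological multisections which are holomorphic near all points over $Z$.
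\end{Proposition}

\begin{proof}
By repeated use of Lemma \ref{onto}, there is an $A$ supported away from $K\cup\varphi^{-1}(Z)$ for which $\cD_A$ is surjective. Let $\chi_k$ be the characteristic function of the complement of the $\frac1k$-neighborhood of $\varphi^{-1}(Z)$. Since $\chi_k\rightarrow1$ almost everywhere, Lemma \ref{ift} applies to
$$\mathcal F(\sigma,\tau)=A\sigma+\chi_k\,\mu(0).$$
The right side vanishes near $K\cup\varphi^{-1}(Z)$ and on the ramification discs.
\end{proof}

\begin{Proposition}\label{remove}
Let $f$ be $\cG^+$-holomorphic. Suppose $f$ is holomorphic near a compact set $K$ and near a point $c\notin K$, and suppose $f(c)$ is $1$-flexible with respect to $\cG$. Then $f$ is approximated on $K$ by $\cG$-holomorphic multisections.
\end{Proposition}

\begin{proof}
We may move $c$ slightly and assume it lies outside the ramification discs. Cover the image of $\text{supp}(\db f)$ by finitely many sets $\Omega\times\frac12U$ from $0$-flexible charts. Lift the square grid of side $h$ from $\com$ to $C$. On each square meeting $\text{supp}(\db f)$, place the cluster of Lemma \ref{cluster}(i), with $x$ and $a$ the values of $f$ and $\partial f/\partial\bar b$ at the center. Let $S_h(\sigma)$ be the sum of all these sources, written in the tubular neighborhood.

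The maps $S_h$ are holomorphic and uniformly bounded on a fixed ball in $C^0(C,\sN)$. By Cauchy's estimates, the sources and their derivatives are uniformly Lipschitz. On each square, $f$ is within $O(h)$ of the constant $x$, so the average of $S_h(0)-\mu(0)$ is $O(h)$. Therefore
$$S_h(0)\rightarrow\mu(0)\quad\text{weakly}.$$
The restriction of $DS_h(0)\sigma$ to a square depends only upon $\sigma$ on that square. Let $A_h$ be the matrix-valued function obtained by applying $DS_h(0)$, square by square, to the coordinate frame of $\sN$. For continuous $\sigma$,
$$DS_h(0)\sigma-A_h\sigma\rightarrow0\quad\text{uniformly}.$$
Along a sequence $h\rightarrow0$, the $A_h$ converge weakly to a bounded $A$.

If $\cD_A$ is not surjective, apply Lemma \ref{onto} near $c$, in the $1$-flexible chart, to obtain $Q$ and $\Lambda$. On each grid square inside $Q$, add the cluster of Lemma \ref{cluster}(ii), with $x$ the value of $f$ at the center. On such a square, $S_h(0)$ has average $O(h)$, and $A_h$ has average $DT(x)+O(h)$.\footnote{The passage to the tubular neighborhood adds a term to $A_h$ which is $S_h(0)$ times a smooth factor. This term has average $O(h)$.} So the weak limit of $S_h(0)$ is unchanged. Along a subsequence, the weak limit of $A_h$ becomes $A+A'$, where $A'$ is supported on $Q$ and $|A'-\Lambda|\leq|\Lambda|/10$ there. The dimension of the cokernel drops. After finitely many such steps on disjoint squares, $\cD_A$ is surjective.

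Lemma \ref{ift} now gives solutions of
$$\mathcal F(\sigma,\tau)=S_h(\sigma)$$
which tend to 0. Modify the solution on the ramification discs as explained after \eqref{ram}. On the disc $\Delta$ of each source, replace it by the $\cG$-holomorphic section provided by the definition. The result is a $\cG$-holomorphic multisection. The source discs stay away from $K$. Each replacement changes the homology class by a class in $\pi^{-1}(\Delta)$, on which $K_X$ has degree 0.
\end{proof}

\section{Chains on a Kummer surface}\label{chains}

\subsection{The 32 lines}
Let $Y_0\subset\proj^5$ be the nonsingular degree 8 model of the Kummer surface of a genus 2 curve, see \cite[Chapter 6]{GH}. It contains two systems of 16 disjoint lines. Each line meets 6 lines of the other system. Any two lines of one system are met by exactly two lines of the other. The union $D$ of the 32 lines is a normal crossings divisor in $|\mathcal O(4)|$.

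Fix a line $M$ and four lines $L_0,L_1,L_2,L_3$ meeting $M$. For $k=1,2,3$, let $M_k\neq M$ be the second line meeting $L_0$ and $L_k$. The three cycles
\begin{equation}\label{cycles}
(L_0,M,L_k,M_k)
\end{equation}
have classes $\alpha_k=L_0+M+L_k+M_k$. Since $\alpha_k^2=0$ and $\alpha_k\cdot\alpha_l=2$ for $k\neq l$, these classes are linearly independent.

A {\em walk} is a sequence of lines $(l_j)_{j\in\Z}$ in which $l_{j-1}$ and $l_j$ meet at a node $q_j$ of $D$, and $q_j\neq q_{j+1}$. The cycles \eqref{cycles} can be traversed one after another in any order. Every finite piece of a walk can be continued, in each direction, to reach them in a bounded number of steps. Indeed, $D$ is connected, and a reversal of direction can be avoided by inserting a cycle of length 4.

\subsection{Coordinates}
Let $\cY\rightarrow\cS$ be the Kuranishi family of $Y_0$ over a small ball. Let $\omega_s$ be a holomorphic family of symplectic forms on the fibers $Y_s$.

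For each ordered pair of distinct nodes $(q,q')$ on a line, fix a coordinate on the line with a zero at $q$, a pole at $q'$, and absolute value less than $\frac18$ at the other nodes. Along a walk, let $v_j$ be the coordinate on $l_j$ for $(q_j,q_{j+1})$, and let $u_{j+1}=1/v_j$.

\begin{Lemma}\label{coords}
After shrinking $\cS$, there are a star-shaped neighborhood $W\subset\com^2$ of
$$\{xy=0,\ |x|\leq2,\ |y|\leq2\}$$
and, for each triple $(q_{j-1},q_j,q_{j+1})$, an open embedding $\cS\times W\rightarrow\cY$ over $\cS$ with the following properties at $s=0$. The $x$-axis is $l_{j-1}$ with $x=u_j$, the $y$-axis is $l_j$ with $y=v_j$, and $\omega_0/(dx\wedge dy)$ is constant on the axes.
\end{Lemma}

\begin{proof}
The affine nodal curve $(l_{j-1}\cup l_j)\setminus\{q_{j-1},q_{j+1}\}$ has a Stein neighborhood in $Y_0$ by \cite{Siu}. The restriction of $\mathcal O(-l_j)$ to the curve is generated by a section equal to $u_j$ on $l_{j-1}$ and to a constant multiple of the conormal vector $\omega_0(\partial_{v_j},\cdot)$ on $l_j$. The constant is fixed by agreement at $q_j$. By Cartan's Theorem B, the section extends to a function $x$. Construct $y$ in the same way. Then $dx\wedge dy$ is a nonzero constant multiple of $\omega_0$ along each branch, and the two constants agree at $q_j$. Finally, extend $x$ and $y$ to a Stein neighborhood in $\cY$.
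\end{proof}

Only finitely many coordinate systems occur, so all constants below are independent of the walk. The transition from system $j$ to system $j+1$ is defined near $x=0$, $\frac12\leq|y|\leq2$. We denote it by $\Phi_j(s;x,y)$. By Lemma \ref{coords},
\begin{equation}\label{trans}
\Phi_j(0;x,y)=\big(y^{-1}+p_j(y)\,x,\ k_jy^2x\big)+O(x^2),\qquad k_j\in\com^* .
\end{equation}

In system $j$, choose a primitive of $\omega_s$ on $W$ which is holomorphic in $s$. The {\em action} $a_j^s(\gamma)$ of a loop $\gamma$ is the integral of the primitive. If $\gamma$ is close to the positively oriented circle $|u_{j+1}|=1$, Stokes' theorem gives
\begin{equation}\label{stokes}
a_{j+1}^s\big(\Phi_j(s;\gamma)\big)=a_j^s(\gamma)+\int_{[l_j]}\omega_s .
\end{equation}
This exact identity will prevent errors from accumulating along a chain.

\subsection{The model equations}
Fix a walk and an integer $N\geq 2$. For $-N\leq j\leq N$, consider the {\em neck}
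$$A_j=\{(u,v):\ uv=t_j,\ |u|<2,\ |v|<2\}.$$
We set $t_{\pm N}=0$, and keep only the disc $v=0$ in $A_N$ and only the disc $u=0$ in $A_{-N}$. For $-N\leq i<N$, the $i^{th}$ {\em overlap} is the annulus $\frac12<|u|<2$. It is embedded in $A_i$ by $(t_iu,1/u)$ and in $A_{i+1}$ by $(u,t_{i+1}/u)$. For small $t_j$, gluing along the overlaps yields a compact curve of genus 0, possibly nodal.

We look for maps
$$F_j=(u+\xi_j,\ v+\eta_j):A_j\rightarrow W .$$
Each of $\xi_j$ and $\eta_j$ is the sum of a bounded holomorphic function of $|u|<2$ and one of $|v|<2$. They depend only on $u$ for $j=N$, and only on $v$ for $j=-N$. We impose the normalizations
\begin{equation}\label{gauge}
\partial_v\eta_j(0,0)=0\ \ (j<N),\qquad\xi_N(0)=0,\qquad\eta_{-N}(0)=0 .
\end{equation}
Let $a_j^s(F_j)$ be the action of $F_j$ on the unit circle of an overlap in $A_j$. By Cauchy's theorem, it does not depend upon the overlap, and it vanishes if $t_j=0$.

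The number $t_0$ is a parameter. The unknown $\mathbf Z$ consists of all the $\xi_j,\eta_j$, the $t_j$ for $0<|j|<N$, and further complex numbers $z_+$, $z_-$, and $c_i$ for $-N\leq i<N$. The model equations are
\begin{align}
F_{i+1}-\Phi_i(0;F_i)-(0,c_i/u)&=0&&\text{on the $i^{th}$ overlap},\label{m1}\\
\pm\big(a_j^0(F_j)-a_0^0(F_0)\big)-\tfrac{|j|}N\,z_\pm&=0&&\text{for } 0<\pm j\leq N.\label{m2}
\end{align}
Let $\cR(t_0,\mathbf Z)$ be the collection of left sides. Both $\mathbf Z$ and $\cR$ are measured by the supremum of the sup norms of their entries. The map $\cR$ is holomorphic and bounded on a ball about the origin, with radius and bound independent of the walk and of $N$. Moreover, $\cR(0,0)=0$. We take the ball small enough that $|t_j|<\frac14$ and $|z_\pm|<1$.

\begin{Lemma}\label{model}
The following statements hold uniformly in the walk and in $N$.
\begin{enumerate}
\item[(i)] For small $t_0$, the map $\cR(t_0,\cdot)$ has a unique zero near the origin. So does every holomorphic map within a small distance $\eps$ of $\cR(t_0,\cdot)$ on the ball. The two zeros differ by $O(\eps)$ and depend holomorphically on parameters.
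\item[(ii)] Let $\Psi(u,v)=F_0(u,v)$, where $F_0$ is the solution for $t_0=uv$. For $|u|,|v|<1$ and $uv$ small,
$$\Psi(u,v)=\big(u+O(u^2v),\ v+O(uv^2)\big).$$
\end{enumerate}
\end{Lemma}

\begin{proof}
At the origin, the linear part of $a_j^0(F_j)$ is $d_jt_j$. Here $d_j\neq0$ is, up to sign, $2\pi i$ times the constant value of $\omega_0/(dx\wedge dy)$ on the axes. By \eqref{trans}, the linear part of $\cR$ has entries
\begin{gather}
\pm(d_jt_j-d_0t_0)-\tfrac{|j|}N\,z_\pm,\label{l1}\\
\eta_{i+1}(u,0)+(t_{i+1}-k_it_i-c_i)\,u^{-1}-k_iu^{-2}\xi_i(0,u^{-1}),\label{l2}\\
\xi_{i+1}(u,0)+u^2\eta_i(0,u^{-1})-p_i(u^{-1})\big(t_iu+\xi_i(0,u^{-1})\big).\label{l3}
\end{gather}
Prescribe $t_0$ and the values of these entries. The cases $j=\pm N$ of \eqref{l1} determine $z_\pm$, and the other cases determine the $t_j$. The three terms of \eqref{l2} involve the powers $u^{\geq0}$, $u^{-1}$, and $u^{\leq-2}$. Hence \eqref{l2} determines $\eta_{i+1}(u,0)$, $c_i$, and $\xi_i(0,v)$. With \eqref{gauge}, all constant terms of the $\xi_j,\eta_j$ are now known. The remaining unknowns in \eqref{l3} are the nonconstant part of $\xi_{i+1}(u,0)$, which contributes $u^{\geq1}$, and the part of $\eta_i(0,v)$ of order at least 2, which contributes $u^{\leq0}$. So these are determined as well.

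The Laurent projections are bounded in the sup norm on the annulus. Each step uses a bounded number of entries. Therefore $D_{\mathbf Z}\cR(0,0)$ has a uniformly bounded inverse. Statement (i) follows from Cauchy's estimates and the contraction principle.

The $t_0$-derivative of the solution at $t_0=0$ makes \eqref{l2} vanish. So the derivatives of $\xi_0(0,v)$ and $\eta_0(u,0)$ are zero. Hence $\xi_0=O(t_0u)+O(t_0^2)$ and $\eta_0=O(t_0v)+O(t_0^2)$, which proves (ii).
\end{proof}

\subsection{Closing the chains}
A disc $\Omega\subset B$ is {\em $\eps$-balanced} if, near $\overline\Omega$, the fibration $\pi$ is the pull-back of $\cY$ by a holomorphic map $\iota$ to $\cS$ with $|\iota|\leq\eps$, and the periods
$$e_k(b)=\int_{\alpha_k}\omega_{\iota(b)},\qquad k=1,2,3,$$
satisfy two conditions:
\begin{enumerate}
\item[(i)] for each $b\in\Omega$, the origin is interior to the triangle in $\com$ with vertices $e_k(b)$,
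\item[(ii)] the functions $e_k$ are linearly independent over $\R$.
\end{enumerate}
The coordinates of Lemma \ref{coords} then provide charts over $\Omega$. In each system, let
$$E=y\,\partial_y-x\,\partial_x .$$

\begin{Proposition}\label{tooth}
Fix a coordinate system and a point $(0,y_0)$ with $|y_0|<\frac18$. There is a ball $U_0$ about this point with the following property. Let $\eps$ be small, let $\Omega$ be $\eps$-balanced, and let $R>0$. For every sufficiently small disc $\Delta\subset\Omega$ and every $c\in\com$ with $|c|\leq R$, there is an $\emptyset$-source on $\Delta$, in the chart $\Omega\times U_0$, of size $O(|c|)$ and with mean $cV$, where
\begin{equation}\label{field}
V=E+O\big(|x|^2|y|+|x||y|^2+\eps\big).
\end{equation}
The ball and the implied constants do not depend upon $\Omega$, $\eps$, or $R$.
\end{Proposition}

\begin{proof}
Let $\Delta$ have center $\beta$ and radius $h$. We may assume $c\neq0$. The constants in terms written $O(h)$ may depend upon $\Omega$ and $R$. For small $h$, these terms are absorbed by $O(\eps)$.

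\medskip\noindent{\bf Step 1: the walk.}
For $b_0\in\Omega$, let $\mu_k(b_0)>0$ be the barycentric coordinates of the origin in the triangle. The holomorphic function
$$e_{b_0}(b)=\tfrac14\sum_k\mu_k(b_0)\,e_k(b)$$
vanishes at $b_0$. The zero is simple for a dense set of $b_0$. Otherwise $\sum\mu_ke_k'=0$ on an open set. Differentiating $\sum\mu_ke_k=0$ and $\sum\mu_k=1$ then shows that the $\mu_k$ are locally constant there, contrary to (ii).

Choose $\beta_+$ and $\beta_-$ in this dense set, within $|c|h^3$ of $\beta+ch^2$ and $\beta$ respectively. Write $e_\pm=e_{\beta_\pm}$. There is a sequence of the letters $1,2,3$ in which $k$ occurs $\mu_k(\beta_+)n+O(1)$ times among the first $n$ terms: always choose the letter with the largest deficit. Choose a walk which has the given coordinate system at $q_0$ and which, after a bounded number of forward steps, runs through the cycles \eqref{cycles} in this order. Do the same in the backward direction with $\beta_-$.

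Let $I_j=\{0,\dots,j-1\}$ for $j>0$, and $I_j=\{j,\dots,-1\}$ for $j<0$. The period of every line is $O(\eps)$, so
\begin{equation}\label{sums}
\sum_{i\in I_j}\int_{[l_i]}\omega_{\iota(b)}=|j|\,e_\pm(b)+O(\eps)
\end{equation}
for all $\pm j>0$ and all $b\in\Omega$. Define $b_\pm$ near $\beta_\pm$ as holomorphic functions of the unknowns $z_\pm$ by
\begin{equation}\label{ends}
N\,e_\pm(b_\pm)=z_\pm .
\end{equation}
We take $N$ so large that $|b_\pm-\beta_\pm|\leq|c|h^3$ whenever $|z_\pm|\leq1$.\footnote{By \eqref{sums}, the class of each half of the chain is algebraic at a point within $O(1/N)$ of $b_\pm$. These are the Noether-Lefschetz points mentioned in the introduction.} Let
$$s_\pm=\iota(b_\pm),\qquad r=b_+-b_-=ch^2(1+O(h)).$$

\medskip\noindent{\bf Step 2: the base coordinate.}
Introduce parameters $|u_*|,|v_*|<\frac14$ with $t_0=u_*v_*$ small. Let
$$m=\frac{b-b_-}{b-b_+} .$$
Map the $b$-sphere to the glued curve as follows. In $A_j$, use the coordinates $(u,v)=(U_j,V_j)$, where
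\begin{gather*}
V_j=v_*t_1\cdots t_j\,m\quad(j\geq0),\qquad U_j=u_*t_{-1}\cdots t_j/m\quad(j\leq0),\\
U_{j+1}V_j=1,
\end{gather*}
on the region where $|U_j|,|V_j|<2$. If a coefficient vanishes, the corresponding function is identically zero and the later regions are empty. The regions cover the sphere, and only consecutive regions meet.

On the $i^{th}$ overlap, we define $m$, and hence $b$, by
$$1/m=v_*t_1\cdots t_i\,u\quad(i\geq0),\qquad m=u_*t_{-1}\cdots t_{i+1}/u\quad(i<0).$$
These formulas agree with the map above, and make $b$ holomorphic in $u$, $\mathbf Z$, $u_*$, and $v_*$. With the sign $+$ for $i\geq0$ and $-$ for $i<0$,
\begin{equation}\label{decay}
b-b_\pm=O\big(4^{-|i|}\,|r|\big).
\end{equation}
All regions with $j\neq0$ lie within $O(|r|)$ of $\beta$.

\medskip\noindent{\bf Step 3: the equations.}
Given $w\in C^0(\Delta,U_0)$, let $\widehat w$ be its Cauchy integral over the circle $|b-\beta|=h/2$. Then $\widehat w(\beta)\in U_0$. Set
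$$\widetilde F_0=F_0+\widehat w(b)-\widehat w(\beta),\qquad\widetilde F_j=F_j\quad(j\neq0).$$
On the two overlaps in $A_0$, we have $\widetilde F_0-F_0=O(|r|/h)=O(h)$. On the $i^{th}$ overlap, let
$$P_i=\Phi_i\big(\iota(b);\widetilde F_i\big)+F_{i+1}-\widetilde F_{i+1} .$$
Consider the equations
\begin{align}
F_{i+1}-P_i-(0,c_i/u)&=0,\label{t1}\\
\sum_{i\in I_j}\Big(a_{i+1}^{s_\pm}(F_{i+1})-a_{i+1}^{s_\pm}(P_i)\Big)&=0\qquad\text{for }0<\pm j\leq N.\label{t2}
\end{align}
By \eqref{decay}, the difference $P_i-\Phi_i(s_\pm;F_i)$ is $4^{-|i|}O(h)$, which is summable in $i$. By \eqref{stokes}, the sum \eqref{t2} telescopes to
$$\pm\big(a_j^{s_\pm}(F_j)-a_0^{s_\pm}(F_0)\big)-\sum_{i\in I_j}\int_{[l_i]}\omega_{s_\pm}+O(h).$$
By \eqref{sums} and \eqref{ends}, this differs from \eqref{m2} by $O(\eps)$. Also, \eqref{t1} differs from \eqref{m1} by $O(\eps)$. Lemma \ref{model} gives a solution of \eqref{t1} and \eqref{t2}, holomorphic in $(u_*,v_*,w)$ and within $O(\eps)$ of the model solution.

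Each summand of \eqref{t2} vanishes, since all the partial sums do. So $P_i$ and $P_i+(0,c_i/u)$ have the same action. Near the origin, the derivative of the action in the direction $(0,1/u)$ is close to $d_{i+1}\neq0$. Hence $c_i=0$, and
\begin{equation}\label{match}
\widetilde F_{i+1}=\Phi_i\big(\iota(b);\widetilde F_i\big)
\end{equation}
on every overlap.

By Lemma \ref{model}(ii), the map $\Psi$ fixes $(0,y_0)$ and has an inverse there on a ball of uniform size. The map $(u_*,v_*)\mapsto F_0(u_*,v_*)$ is within $O(\eps)$ of $\Psi$. If $U_0$ and $\eps$ are small, we can therefore determine $(u_*,v_*)$ holomorphically in $w$ by
$$F_0(u_*,v_*)=\widehat w(\beta).$$

\medskip\noindent{\bf Step 4: the source.}
For $|b-\beta|\geq h/4$, the function
$$G(b)=F_0(u_*/m,\,v_*m)-F_0(u_*,v_*)$$
is holomorphic. Since $m=1+r/(b-b_+)$,
$$G(b)=\frac r{b-\beta}\Big((v\partial_v-u\partial_u)F_0(u_*,v_*)+O(h)\Big).$$
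Let $\chi$ be a cutoff function supported inside $\Delta$, equal to 1 for $|b-\beta|\leq2h/3$, with gradient $O(1/h)$. Define
$$S(w)=-G\cdot\partial\chi/\partial\bar b .$$
Then $S$ is holomorphic in $w$ and has size $O(|c|)$.

Suppose $w$ solves \eqref{src}. Then $w$ is holomorphic for $|b-\beta|<2h/3$, so $\widehat w=w$ for $|b-\beta|<h/2$. If $U_0$ is small, $\widetilde F_0$ takes values in $W$. By \eqref{match}, the maps $\widetilde F_j$, pulled back to the regions of Step 2, define a holomorphic section of $\pi$ over $|b-\beta|<h/2$. For $|b-\beta|>h/4$, this section equals $w+G$. The function $w+\chi G$ continues it holomorphically to $\Delta$ and equals $w$ near $\partial\Delta$. So $S$ is an $\emptyset$-source.

Finally, the Cauchy-Pompeiu formula shows
\begin{equation}\label{cp}
\text{average over $\Delta$ of }\ \ -\frac1{b-\beta}\,\frac{\partial\chi}{\partial\bar b}\ =\ \frac1{h^2}.
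\end{equation}
The field $v\partial_v-u\partial_u$ preserves $t_0=uv$. Hence the mean of $S$ is $cV$ with
$$V=\Psi_*(v\partial_v-u\partial_u)+O(\eps),$$
and \eqref{field} follows from Lemma \ref{model}(ii).
\end{proof}

\subsection{Flexibility near the nodes}
At each node $q$ of $D$, fix one of the coordinate systems centered at $q$.

\begin{Proposition}\label{nodes}
There is a $\lambda>0$ for which the following holds for every node and every $\lambda^3$-balanced disc $\Omega$, with respect to $\cG=\emptyset$.
\begin{enumerate}
\item[(i)] If $U$ is the ball of radius $\lambda$ about $(0,0)$, then $\Omega\times U$ is $0$-flexible.
\item[(ii)] If $U$ is the ball of radius $\lambda^{3/2}$ about $(\lambda,\lambda)$, then $\Omega\times U$ is $1$-flexible.
\end{enumerate}
\end{Proposition}

\begin{proof}
We apply Proposition \ref{tooth} in five coordinate systems, on five disjoint discs inside $\Delta$ of comparable radius, and move the sources to the fixed system. The resulting mean is a linear combination, with coefficients of our choice, of five fields $V_1,\dots,V_5$. The fields depend upon the choices, but the following estimates for $|x|,|y|\leq2\lambda$ do not.

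For each of the two lines through $q$, choose a system whose $y$-axis is that line, with $q$ at a point $y_0\neq0,\infty$. The field $E$ is tangent to the line and nonzero at $q$. By \eqref{field},
$$V_1=\mathbf e_1+O(\lambda),\qquad V_2=\mathbf e_2+O(\lambda)$$
for a fixed basis $\mathbf e_1,\mathbf e_2$ of $\com^2$. This proves (i) for small $\lambda$.

The fixed system, attached to a triple $(q^-,q,q^+)$, gives $V_3=E+O(\lambda^3)$. Next replace $q^-$ by another node on the $x$-axis, at $x=1/p'$ with $p'\neq0$. Let $E'$ be the field $E$ of the new system. It restricts to $-x(1-p'x)\partial_x$ on the $x$-axis and to $y\partial_y$ on the $y$-axis. By Lemma \ref{coords}, its divergence vanishes on the axes. These facts determine its quadratic part:
$$E'=E+p'Q_1+O(\lambda^3),\qquad Q_1=x^2\partial_x-2xy\,\partial_y .$$
Replacing $q^+$ instead leads to $Q_2=2xy\,\partial_x-y^2\partial_y$ and a constant $p''\neq0$. So
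$$V_4=E+p'Q_1+O(\lambda^3),\qquad V_5=E+p''Q_2+O(\lambda^3).$$
The derivatives of $E$, $Q_1/\lambda$, and $Q_2/\lambda$ at $(\lambda,\lambda)$ are
$$\begin{pmatrix}-1&0\\0&1\end{pmatrix},\qquad\begin{pmatrix}2&0\\-2&-2\end{pmatrix},\qquad\begin{pmatrix}2&2\\0&-2\end{pmatrix},$$
a basis of the trace-free matrices.

Let $A\in J_1$ have value $a$ at $(\lambda,\lambda)$ and linear part $\Lambda$. Expand $\Lambda$ in this basis, and form the corresponding combination of
$$V_3,\qquad\frac{V_4-V_3}{p'\lambda},\qquad\frac{V_5-V_3}{p''\lambda}.$$
On $U$, it is within $O(\lambda^2|\Lambda|)$ of an affine map determined by $\Lambda$, with linear part $\Lambda$ and value $a'=O(\lambda|\Lambda|)$ at the center. Add the combination of $V_1,V_2$ corresponding to $a-a'$. The result differs from $A$ by
$$O\big(\lambda|a|+\lambda^2|\Lambda|\big)=O\big(\lambda^{1/2}\|A\|\big),$$
since $\|A\|\geq\max(|a|,\lambda^{3/2}|\Lambda|)$. This proves (ii) for small $\lambda$.
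\end{proof}

\section{Flexibility of the fibers}\label{periods}

\subsection{Periods}
For $b\in B$, let $P_b\subset H^2(X_b,\R)$ be the oriented plane spanned by the real and imaginary parts of a holomorphic 2-form $\omega(b)$. We call $b$ {\em general} if $P_b$ contains no nonzero rational vector and every class of $\text{Pic}(X_b)$ remains algebraic on the nearby fibers.

\begin{Lemma}\label{ae}
Almost every $b\in B$ is general.
\end{Lemma}

\begin{proof}
The second condition excludes a countable set. For a flat rational class $v\neq0$ over a disc, the condition $v\in P_b$ is real analytic. Suppose it holds on the whole disc. Normalize $\omega(b)$ holomorphically by $\langle\omega,v\rangle=1$. The derivative $\omega'$ is orthogonal to $v$ and $\omega$, hence to $\overline\omega$. Differentiating $\langle\omega',\overline\omega\rangle=0$ in $\bar b$ gives $\langle\omega',\overline{\omega'}\rangle=0$. Since $\omega'$ has type $(1,1)$ and is orthogonal to an ample class, $\omega'=0$ by the Hodge index theorem. This contradicts non-isotriviality. So each $v$ excludes a set of measure 0.
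\end{proof}

Let $H=H^2(Y_0,\Z)$. We use the following consequence of Ratner's theorem, due to Verbitsky \cite[Theorem 2.5]{V2}.

\medskip\noindent{\em Let $\Gamma\subset SO(H)$ have finite index. If an oriented positive $2$-plane in $H_\R$ contains no nonzero rational vector, then its $\Gamma$-orbit is dense in the period domain.}

\begin{Lemma}\label{balanced}
For every $\eps>0$, each general point $b_0$ lies in an $\eps$-balanced disc.
\end{Lemma}

\begin{proof}
Identify $H^2(X_b,\Z)$ with $H$ near $b_0$. Since the period map is not constant, the span of the planes $P_b$ is larger than $P_{b_0}$. Choose a basis $w_1,w_2$ of $P_{b_0}$ and a nonzero $w_3\perp P_{b_0}$ in the span. By the Hodge index theorem, $\langle w_3,w_3\rangle<0$. The $w_l$ and the $\alpha_k$ both span nondegenerate 3-dimensional subspaces. By Witt's theorem, the polynomial
$$\delta(\gamma)=\det\big(\langle\alpha_k,\gamma w_l\rangle\big)$$
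is not identically zero on $SO(H_\com)$. By the Borel density theorem, $\delta(\gamma_0)\neq0$ for some $\gamma_0\in SO(H)$.

Write $\delta=\sum\theta_i\delta_i$, where the real numbers $\theta_i$ are independent over $\mathbb Q$ and the $\delta_i$ are integral polynomials in the matrix entries. Choose $i$ with $\delta_i(\gamma_0)\neq0$ and an integer $n>|\delta_i(\gamma_0)|$. Then $\delta(\gamma)\neq0$ for all $\gamma\equiv\gamma_0\bmod n$. For such $\gamma$, the three functions $\langle\alpha_k,\gamma\omega(b)\rangle$ are linearly independent over $\R$.

By the local Torelli theorem, the periods of the $\alpha_k$ define a submersion $(\cS,0)\rightarrow(\com^3,0)$. So the points $s$ with $|s|<\eps$ whose three periods surround the origin form a nonempty open set. Apply Verbitsky's theorem to $\gamma_0P_{b_0}$ and the congruence subgroup of level $n$. We find $\gamma\equiv\gamma_0\bmod n$ for which $\gamma P_{b_0}$ is the period of $Y_s$ for such an $s$.

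By the global Torelli theorem \cite{Huy}, the Hodge isometry $\gamma$ is induced by an isomorphism $X_{b_0}\cong Y_s$, after composition with a sign and with reflections in classes of $\text{Pic}(X_{b_0})$. Since $b_0$ is general, the reflections fix every $\omega(b)$. The family $\cY$ is universal at $s$, so $\pi$ is locally pulled back from $\cY$ by a map $\iota$, with $\omega_{\iota(b)}$ proportional to $\gamma\omega(b)$. A small disc about $b_0$ is $\eps$-balanced.
\end{proof}

\subsection{Discs}
Let $d$ be a holomorphic map from a neighborhood of the closed unit disc $\mathbb D$ to a fiber $X_{b_0}$, with $b_0\in B$. The graph of $d$ has a Stein neighborhood in $\com\times X$ by \cite{Siu}. Flows of holomorphic vector fields there produce a holomorphic family of discs
\begin{equation}\label{spray}
\Xi(b,x,\zeta)\in X_b,\qquad\Xi(b,x,0)=x,\qquad\Xi(b_0,d(0),\zeta)=d(\zeta),
\end{equation}
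for $(b,x)$ in a chart about $d(0)$ and $\zeta$ near $\mathbb D$. The same construction applies to the family $\cY\rightarrow\cS$.

\begin{Lemma}\label{disc}
If the loop $d(\partial\mathbb D)$ lies in $\cG$ and is contractible in $\cG\cap X_{b_0}$, then $d(0)\in\cG^+$.
\end{Lemma}

\begin{proof}
Let $\Delta$, $\beta$, $h$, and $\chi$ be as in Step 4 of Proposition \ref{tooth}, and let $r=ch^2$. For $|b-\beta|\geq|r|$, set
$$\widetilde w(b)=\Xi\Big(b,\ w(b),\ \frac{\chi r}{b-\beta}\Big),\qquad S(w)=-(\partial_x\Xi)^{-1}\,\partial_\zeta\Xi\cdot\frac r{b-\beta}\,\frac{\partial\chi}{\partial\bar b},$$
with the derivatives of $\Xi$ taken at the same point. If $w$ solves \eqref{src}, then $\widetilde w$ is holomorphic and equals $w$ near $\partial\Delta$. If the chart is small, the loop given by $\widetilde w$ on $|b-\beta|=|r|$ is close to $d(\partial\mathbb D)$. In a smooth local trivialization of $\pi$, the contraction of the loop extends $\widetilde w$ over the inner disc as a continuous section with values in $\cG$. So $S$ is a $\cG$-source. By \eqref{cp}, its mean is
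$$c\,\big(\partial_\zeta\Xi(\beta,x,0)+O(h)\big).$$

Replacing $\Xi(b,x,\zeta)$ by $\Xi(b,x+\zeta a,\zeta)$, for small $a\in\com^2$, adds $a$ to $\partial_\zeta\Xi(b,x,0)$. Two choices of $a$ give independent directions. After shrinking the chart, we obtain \eqref{flex} for all $A\in J_0$.
\end{proof}

\subsection{The maximum principle}
Define increasing open sets
$$\cG_0=\emptyset,\qquad\cG_{n+1}=\cG_n^+,\qquad\cG_\infty=\bigcup_n\cG_n .$$

\begin{Proposition}\label{all}
If $b$ is general, then $X_b\subset\cG_\infty$, and $X_b$ contains a point which is $1$-flexible with respect to $\emptyset$.
\end{Proposition}

\begin{proof}
By Lemma \ref{balanced}, $b$ lies in an $\eps$-balanced disc for $\eps$ as small as we like. We identify $X_b$ with $Y_s$, where $s=\iota(b)$. Proposition \ref{nodes} proves the second claim. It also shows that the coordinate balls of radius $\lambda/2$ about the nodes lie in $\cG_1$.

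Every point of $D$ is the center of a disc in $D$ with boundary in one of these balls: remove from a line a small disc about a different node. Deform the discs in $\cY$ as in \eqref{spray}. We obtain a neighborhood $\mathcal U$ of $D$ in $\cY$, each point of which is the center of a disc in its fiber with boundary in one of the balls. By Lemma \ref{disc}, $\mathcal U\cap Y_s\subset\cG_2$.

The affine surface $Y_0\setminus D$ carries a strictly plurisubharmonic function. Extend it smoothly to a neighborhood in $\cY$ of the compact set $Y_0\setminus\mathcal U$. For small $\eps$, we get a strictly plurisubharmonic function $\psi$ on $Y_s$ near the compact set
$$Z=X_b\setminus\cG_\infty .$$

Suppose $Z$ is not empty, and let $\psi|_Z$ attain its maximum at $p$. We first arrange that $d\psi\neq0$ at a local maximum. After subtracting a small multiple of the squared distance to $p$, the maximum is strict and the real Hessian at $p$ is nondegenerate. Assume $d\psi(p)=0$. For each small real linear form $l$, the function $\psi+l$ has a unique critical point $p_l$ near $p$, and these points fill a neighborhood of $p$. Also, $(\psi+l)|_Z$ has a local maximum near $p$. If it were always at $p_l$, then $Z$ would contain a neighborhood of $p$, and $\psi$ would have an interior maximum. This is impossible. After replacing $\psi$ by some $\psi+l$ and moving $p$, we have $d\psi(p)\neq0$.

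In suitable holomorphic coordinates at $p$,
$$\psi=\psi(p)+\text{Re}\,z_1+(\text{positive Hermitian form})+O(|z|^3).$$
The boundary of a small disc centered at $p$ in $z_1=0$ lies in $\{\psi>\psi(p)\}$. It is contractible there, by translating the disc to small real $z_1>0$. The contraction avoids $Z$, so by compactness it lies in some $\cG_n$. Lemma \ref{disc} gives $p\in\cG_{n+1}$, a contradiction.
\end{proof}

\section{Density of curves}\label{proofs}

\subsection{Proof of Theorem \ref{hp}}
Choose an unramified point of $C\setminus K$ over a general point of $B$. By Proposition \ref{all} and the connectedness of the fibers, we can change $f$ near this point so that, on a closed disc $\Delta^*\subset C\setminus K$, the map $f$ is holomorphic with values $1$-flexible with respect to $\emptyset$. Such values are $1$-flexible with respect to every $\cG$, and they form an open set. The canonical degree does not change.

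Since $\pi$ is proper, the set of $b\in B$ with $X_b\subset\cG_\infty$ is open. By Lemma \ref{ae} and Proposition \ref{all}, its complement in $\proj^1$ is compact of measure 0. By Proposition \ref{null}, applied to $K\cup\Delta^*$, we may assume $f$ is holomorphic near all points over this complement. The compact set where $f$ is not holomorphic then maps to $\cG_\infty$. So $f$ is $\cG_n$-holomorphic for some $n$.

Choose distinct interior points $c_1,\dots,c_n$ of $\Delta^*$. For $i=n,\dots,1$ in turn, apply Proposition \ref{remove} with $\cG=\cG_{i-1}$, the point $c_i$, and the compact set $K\cup\{c_1,\dots,c_{i-1}\}$. Each step is an arbitrarily good approximation, so the values at the unused points remain $1$-flexible. The final multisection is $\cG_0$-holomorphic, hence holomorphic. \qed

\medskip
We can also arrange birationality. Suppose $K$ contains a fiber of $\varphi$ with no ramification points on which $f$ is injective. The same is then true of a nearby fiber for the holomorphic maps $f_k$. So $f_k$ cannot factor through a cover of degree greater than 1, and is birational onto its image.

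\subsection{Multiple fibers}
Assume $K_X$ is trivial. For $b\in\Sigma$, let $m_b$ be the least multiplicity of a component of $X_b$.

\begin{Lemma}\label{orb}
There is a cover $\kappa:\proj^1\rightarrow\proj^1$ with ramification index $m_b$ at every point over each $b\in\Sigma$, and with simple ramification over $B$.
\end{Lemma}

\begin{proof}
Push the volume form of a holomorphic 3-form on $X$ forward to $\proj^1$. In a local coordinate $b$, the result is $e^{-\psi}|db|^2$ with $e^{-\psi}=\langle\omega(b),\overline{\omega(b)}\rangle$. By the Hodge index theorem, $\psi$ is subharmonic on $B$. It is not harmonic, since $\pi$ is non-isotrivial.

Near a general point of a component of multiplicity $m$ over $b=0$, we have $b=z^m$ for a coordinate $z$ on $X$. Hence $e^{-\psi}\geq c\,|b|^{2/m-2}$ with $c>0$. The curvature of the metric on $T_{\proj^1}$ is thus a positive measure of total degree 2, with mass at least $1-1/m_b$ at each $b\in\Sigma$ and positive mass on $B$. So
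$$\sum_{b\in\Sigma}\Big(1-\frac1{m_b}\Big)<2 .$$

At most three of the $m_b$ exceed 1. If three do, we take the quotient by the corresponding finite subgroup of $PGL_2(\com)$. Otherwise, in a suitable coordinate, we take $P^{m}/Q^{m'}$. Here, $m$ and $m'$ are the two multiplicities, possibly 1, and $P,Q$ are coprime polynomials of degrees $m',m$ with simple roots. By the Riemann existence theorem, the remaining branch points can be split into simple ones and moved off $\Sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{dense}}
Let $(C,c_1,\dots,c_n)$ and $x_1,\dots,x_n\in X$ be given. We may assume the $x_i$ lie over $B$. Choose a meromorphic function $\vartheta$ on $C$ of large degree with $\kappa(\vartheta(c_i))=\pi(x_i)$. Replace $\vartheta$ by a nearby general pencil in the same very ample linear system. Then $\varphi=\kappa\circ\vartheta$ has index $m_b$ at all points over $b\in\Sigma$, has simple ramification over $B$, and is unramified at the $c_i$.

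Choose holomorphic lifts of $\varphi$ to $X$ on small disjoint discs as follows:
\begin{enumerate}
\item[(i)] at the points over $b\in\Sigma$, discs transverse to a component of multiplicity $m_b$,
\item[(ii)] at the other ramification points, immersions,
\item[(iii)] at each $c_i$, a lift with value close to $x_i$,
\item[(iv)] at the points of one further fiber of $\varphi$, lifts with distinct values.
\end{enumerate}
Since $K3$ surfaces are simply connected, these lifts extend to a topological multisection $f$. Its canonical degree is 0. Apply Theorem \ref{hp} with $K$ the finite set of points in (iii) and (iv). \qed

\subsection{Proof of Theorem \ref{runge}}
We may assume $f$ is defined on a proper open subset of $C$, which is Stein. Since the fibers are reduced, the critical locus of $\pi$ has codimension at least 2. By the transversality theorem for maps from Stein manifolds \cite[Chapter 8]{For}, a small perturbation near $K$ makes $f$ an embedding which avoids the critical locus.

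On a Stein neighborhood of the graph of $f$, there is a holomorphic vector field tangent to $X$ whose image under $d\pi$ does not vanish along the graph. Using its flow, we can lift every holomorphic map close to $\pi\circ f$ to a holomorphic embedding close to $f$, on a smaller neighborhood of $K$.

By Runge's theorem for meromorphic functions on $C$, the map $\pi\circ f$ is approximated near $K$ by maps $\varphi:C\rightarrow\proj^1$ of large degree. After passing to a nearby general pencil, $\varphi$ has simple ramification and is unbranched over $\Sigma$. Lift $\varphi$ near $K$ as above. Extend the lift to a topological multisection which is injective on a general fiber of $\varphi$ and holomorphic near that fiber, as in the proof of Theorem \ref{dense}. Theorem \ref{hp} provides the maps $f_k$.

In genus 0, there are biholomorphisms $(C,j)\rightarrow(C,j_k)$ converging to the identity. Composing with them proves the last assertion. \qed

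\end{document}
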